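\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\Rcal}{\mathcal R}
\newcommand{\Tcal}{\mathcal T}
\newcommand{\gfr}{\mathfrak g}
\newcommand{\dd}{\mathbf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title{Traverso bounds on Newton strata for shtukas and displays}
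\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every unramified reductive group, every cocharacter and every isogeny class, we find the exact truncation levels at which the local shtukas or displays in that class are determined up to isogeny and up to isomorphism. For $p$-divisible groups this confirms an expectation of Lau, Nicole, and Vasiu. The upper bounds come from a maximum principle on the Bruhat--Tits building. They extend to parahoric level for all connected reductive groups.
\end{abstract}

\maketitle

\section*{Introduction}

Over an algebraically closed field, a local shtuka or a display is an element of a loop group taken up to Frobenius conjugation, and to truncate it is to know this element to finite precision. Some finite precision always suffices to recover the object. In this paper we determine how much is needed in each isogeny class.

Let $F$ be a non-archimedean local field with uniformizer $z$. Let $L$ be a complete unramified extension with algebraically closed residue field $k$ and Frobenius $\sigma$. Let $\Gcal$ be a reductive or, more generally, a parahoric group scheme over $O_F$ with generic fiber $G$. Put $K=K_0=\Gcal(O_L)$ and $K_N=\ker(K\to\Gcal(O_L/z^N))$. For $b\in G(L)$, the \emph{isogeny cutoff} $c(b)$ is the least $N\ge1$ such that $K_Nb$ lies in the $\sigma$-conjugacy class $[b]$. The \emph{isomorphism number} $n(b)$ is the least $N\geq1$ such that $K_Nb$ lies in the $K$-$\sigma$-conjugacy class of $b$.

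Suppose that $\Gcal$ is reductive and that $F=\mathbb F_q(\!(z)\!)$ (resp.\ $F=\QQ_p$). Then local shtukas (resp.\ displays) of type $\mu$ over $k$ correspond to $K$-$\sigma$-conjugacy classes in $Kz^\mu K$. By the quotient presentations of Viehmann and Wedhorn \cite[Sections 6.3, 7.2]{VW}, two elements $b,b'$ have isomorphic $N$-truncations exactly when $b'$ is $K$-$\sigma$-conjugate to an element of $K_Nb$.

\subsubsection*{Earlier work}

Viehmann and Wedhorn prove that $n(b)$ is bounded in terms of $G$ and $\mu$ \cite[Sections 6.4, 7.2]{VW}; for crystals with additional structure see also Vasiu \cite{Va1}. Their bound depends on a finiteness theorem for affine Deligne--Lusztig varieties \cite{RZ,CN,HV} and is not given by a formula in $\mu$.

Much more is known for $p$-divisible groups, where the question goes back to Traverso \cite{Tr}. Extending \cite{NV}, Lau, Nicole, and Vasiu \cite{LNV} compute the largest isogeny cutoff in each isogeny class. They show that a non-ordinary group of codimension $c$ and Newton polygon $\nu$ has isomorphism number at most $\lfloor2\nu(c)\rfloor$. They expect this to be optimal for all $\nu$ and prove it for isoclinic $\nu$. For $F$-crystals the isomorphism number is computed by Vasiu's level torsion \cite{Va2,Xi2,Ni1}. Xiao \cite{Xi1} bounds it in the isoclinic case, and shows that his bound is not always optimal.

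\subsection*{General results}

For a $\sigma$-orbit $O$ of simple roots let $\omega_O$ be the sum of the corresponding fundamental weights. For a dominant $\mu$ and a Newton point $\nu$ put
\[
\lambda_O=\pair{\omega_O}{\mu-\nu},\qquad m=\max_O\lambda_O .
\]
We call $O$ a \emph{break} of $\nu$ if $\pair\alpha\nu>0$ for $\alpha\in O$. For $\mathrm{GL}_h$, the number $m$ is the largest vertical distance between the Newton and the Hodge polygon.

\begin{introtheorem}[Theorems~\ref{Upper} and~\ref{Lower}]\label{ThmA}
Let $\Gcal$ be reductive, let $\mu$ be a dominant cocharacter, and let $[b_0]\in B(G,\mu)$ have Newton point $\nu$. Let $b$ run through $[b_0]\cap Kz^\mu K$.
\begin{enumerate}
\item The largest value of $n(b)$ is $\max\{1,\lfloor 2m\rfloor\}$.
\item The largest value of $c(b)$ is the least integer $N\ge1$ such that $N\geq m$ and $N>\lambda_O$ for every break $O$ of $\nu$.
\end{enumerate}
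\end{introtheorem}

There is no condition on $\mu$, on the type of $G$, or on the characteristic. Since $m$ is largest for the basic class, the theorem also contains the best constant in the theorem of Viehmann and Wedhorn. The upper bounds need neither reductive models nor unramified groups.

\begin{introtheorem}[Theorem~\ref{Upper}]\label{ThmB}
Let $G$ be any connected reductive group over $F$, let $\Gcal$ be a parahoric model, and let $x$ be a rational point of its facet. Form the orbits $O$ with respect to a lift of Frobenius to a separable closure of $F$. For $b\in G(L)$ let $\nu$ be its Newton point and let $\mu$ be the vectorial distance from $x$ to $b\sigma(x)$. Then
\[
c(b)\le\lfloor m\rfloor+1,\qquad n(b)\le\max\{1,\lceil 2m\rceil\}.
\]
\end{introtheorem}

We do not claim that these bounds are attained for every parahoric.

\subsection*{Applications}

For $\mathrm{GL}_h$, Theorem~\ref{ThmA} gives the largest isomorphism number of an $F$-crystal with prescribed Hodge and Newton polygons. For $\mu=(1^d,0^c)$ one has $m=\nu(c)$, and $n(b)$ is the isomorphism number of the associated $p$-divisible group \cite[3.2.2]{Va1}. Hence the expectation of Lau, Nicole, and Vasiu holds.

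\begin{introcorollary}
Every non-ordinary isogeny class of $p$-divisible groups over $k$, of codimension $c$ and Newton polygon $\nu$, contains a group with isomorphism number $\lfloor2\nu(c)\rfloor$.
\end{introcorollary}

\subsection*{Methods}

\subsubsection*{A maximum principle}

We regard $m$ as a function of the point $x$ of the building. Roughly speaking, a function whose slopes are roots, and which vanishes where $m$ does, is bounded by $m$ (Theorem~\ref{MaxPrinciple}). Applied to the depth at which a perturbation can change the Newton point, this bounds the isogeny cutoff.

\subsubsection*{Generic perturbations}

We then perturb $b$ by variables whose Frobenius conjugates are independent, and apply the principle to the size of a derivative. The two applications together bound the level torsion by $2m$ (Proposition~\ref{LevelTorsion}). To exponentiate this estimate we lift $b$ to residue characteristic zero. The lower bounds are found on a loop version of Steinberg's cross-section.

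\tableofcontents

\subsection*{Notation}

The residue field of $F$ has $q$ elements and characteristic $p$, and $[s]\in O_L$ is the Teichm\"uller lift of $s\in k$. Quotients such as $K/K_N$ are viewed as perfect algebraic groups over $k$.

Let $R$ be the absolute root system, $W$ its Weyl group, and $V$ the real span of the coroots. We identify $V$ with its dual by a scalar product invariant under $W$ and $\sigma$, and we project cocharacters to $V$. The dominant conjugate of $\xi\in V$ is $\xi^+$. We write $\xi\le\xi'$ if $\xi'-\xi$ is a non-negative combination of simple roots. The fundamental weights are $\omega_\alpha$. If $R$ is empty we put $m=0$.

\section{A maximum principle on the building}

\subsection{Operators and their Newton points}\label{Setting}

In the first three sections, $E$ is a field that is complete for a discrete valuation $v\colon E^\times\to\QQ$, and $\sigma$ is an automorphism of $E$ that preserves $v$ and fixes a uniformizer. The residue field is arbitrary. Let $G\supseteq T$ be a pinned split reductive group over $\ZZ$, with root homomorphisms $u_\alpha$ and root vectors $e_\alpha\in\gfr$. Let $\sigma$ act on $G(E)$ through the coefficients, composed with a pinned automorphism of finite order. An \emph{operator} is an element $\phi\in G^{\ad}(E)\sigma$. It acts on $G(E)$, on $\gfr(E)$, and on the reduced building $\Bcal$ \cite{BT}.

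We identify the standard apartment with $V$ so that $\chi(c)$ translates by $v(c)\chi$. For $x\in V$ and $X_T\in\operatorname{Lie}T(E)$ put
\[
v_x\Bigl(X_T+\sum c_\alpha e_\alpha\Bigr)=\min\bigl\{v(X_T),\ v(c_\alpha)-\pair\alpha x\bigr\}.
\]
For $r\ge0$, the group $G_{x,r}$ is generated by the $u_\alpha(c)$ with $v(c)-\pair\alpha x\ge r$ and by the congruence subgroup of level $r$ of $T(O_E)$. For $r>0$ it is the product of these subgroups in any order. Both definitions extend equivariantly to $x\in\Bcal$. The group $G_{x,0+}$ fixes a neighborhood of $x$.

The vectorial distance $\dd(x,y)$ is $(y-x)^+$, computed in any apartment. It satisfies the triangle inequality for $\le$ \cite[5.2.8]{Co}. It is therefore convex along pairs of geodesics. Indeed, if $x,y$ are the midpoints of $[o,x']$ and $[o,y']$, then $\dd(x,y)\le\frac12\dd(x',y')$, as one sees by cutting $[x',y']$ into pieces that share an apartment with $o$. Two applications of this give midpoint convexity.

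By \cite{Br} and \cite[II.6.8]{BH}, an operator has a fixed point or an axis. We call a point $y$ \emph{straight} if it is fixed or lies on an axis. Then $\dd(y,\phi^ny)=n\nu_\phi$ for $n\ge0$, where $\nu_\phi$ is dominant and $\sigma$-invariant. For $E=L$ and $\phi=b\sigma$ this is the Newton point of $b$. The triangle inequality gives $\nu_\phi=\lim\frac1n\dd(x,\phi^nx)$ for all $x$, and Mazur's inequality
\begin{equation}\label{Mazur}
\pair{\omega_O}{\dd(x,\phi x)}\ge\pair{\omega_O}{\nu_\phi}.
\end{equation}
For a dominant $\sigma$-invariant $\eta\in V$ we put
\[
m_{\phi,\eta}(x)=\max_O\pair{\omega_O}{\dd(x,\phi x)-\eta},\qquad m_\phi=m_{\phi,\nu_\phi}.
\]
These numbers do not change under extensions of $(E,v,\sigma)$.

Let $P^+_\phi$ and $P^-_\phi$ be the stabilizers of the forward and the backward end of an axis; both are $G$ if $\nu_\phi=0$. They are opposite $\phi$-stable parabolic subgroups, with common Levi subgroup $M_\phi$ and unipotent radicals $U_\phi^\pm$. The operator $\phi$ contracts $U_\phi^-(E)$, and $\phi^{-1}$ contracts $U_\phi^+(E)$.

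\subsection{The local structure of an operator}

A \emph{flat} is a non-empty intersection of walls in an apartment, the apartment itself included. The next lemma is a version for buildings of B\'edard's algorithm, cf.\ \cite{Lu}.

\begin{lemma}\label{Flat}
For every $x\in\Bcal$, some element of $\phi G_{x,0+}$ stabilizes a flat through $x$.
\end{lemma}

\begin{proof}
We use descending induction on the dimension of the facet of $x$. Let $A$ be an apartment through $x$ and $\phi x$, and let $\Ecal\subseteq A$ be the affine span of this facet.

Suppose that $\phi x\in\Ecal$. The facet of $\phi x$ then also spans $\Ecal$. Choose $g\in G_{\phi x,0}$ with $g\phi A=A$, so that $g\phi\Ecal=\Ecal$. All walls of $A$ through $\phi x$ contain $\Ecal$. Hence $g=g_0h$, where $g_0$ fixes $\Ecal$ pointwise and $h\in G_{\phi x,0+}$. Thus $h\phi\in\phi G_{x,0+}$ stabilizes $\Ecal$.

Otherwise a point $x'\neq x$ of $[x,\phi x]$ near $x$ lies in a larger facet. By induction and a conjugation, $h\phi$ stabilizes a flat through $x'$ for some $h\in G_{x',0+}$. This flat contains $x$. An affine function that is positive at $x'$ is positive at $x$ or at $\phi x$. So $h=h_1h_2$ with $h_1\in G_{x,0+}$ and $h_2\in G_{\phi x,0+}$. The conjugate $h_2\phi h_1\in\phi G_{x,0+}$ has the required property.
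\end{proof}

Thus there are an apartment $A$ through $x$, an intersection $V'\subseteq V$ of root hyperplanes, a vector $\mu\in V'$, and $w\in W\sigma$ with $wV'=V'$, such that in $A$ we have
\begin{equation}\label{LocalForm}
\phi(x+\xi)=x+\mu+w\xi\qquad\text{for all small }\xi\in V'.
\end{equation}

\begin{lemma}\label{HN}
Suppose that $\zeta\in V'\cap W\omega_O$ is fixed by $w$ and lies in a closed Weyl chamber with $\mu$. Then $\pair{\omega_O}{\mu^+}=\pair{\omega_O}{\nu_\phi}$.
\end{lemma}

\begin{proof}
The function $D=\pair{\omega_O}{\dd(\cdot,\cdot)}$ is $\phi$-invariant. Let $y=x+\eps\zeta$ with $\eps>0$ small, so that $\phi y=y+\mu$. For $x'\in\Bcal$ near $x$, choose an apartment through $x'$ and $\phi y$. It contains $x$. It also contains $y$, because $y$ lies in every half-apartment of $A$ containing $x$ and $\phi y$. Identify it with $A$ by an isomorphism fixing the intersection. Then $D(x',\phi y)\ge\pair\zeta{\phi y-x'}$, and $D(x',y)=\pair\zeta{y-x'}$ if $x'$ is near enough to $x$. Therefore
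\[
D(x',\phi x')\ge D(x',\phi y)-D(x',y)\ge\pair\zeta\mu=D(x,\phi x).
\]
So $x$ is a local, hence a global, minimum of the convex function $x'\mapsto D(x',\phi x')$. By \eqref{Mazur} the minimum is $\pair{\omega_O}{\nu_\phi}$.
\end{proof}

\begin{proposition}\label{Descent}
Suppose that $\nu_\phi\le\eta$ and $m_{\phi,\eta}(x)>0$. Then there is an apartment $A$ through $x$ with the following property. For all $\beta\in R\cup\{0\}$ and $C>1$ there are points $x'\in A$ arbitrarily near $x$ such that
\[
C\bigl(m_{\phi,\eta}(x')-m_{\phi,\eta}(x)\bigr)<\min\{0,\pair\beta{x'-x}\}.
\]
\end{proposition}

\begin{proof}
By \eqref{LocalForm} and Lemma~\ref{HN}, this follows from Lemma~\ref{RootLemma} in the appendix.
\end{proof}

\subsection{The maximum principle}

A \emph{root function} on an apartment is a function which in a chart has the form $\pair\beta\cdot+n$, with $\beta\in R\cup\{0\}$ and $n\in v(E^\times)$.

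\begin{theorem}\label{MaxPrinciple}
Let $\eta$ be dominant, $\sigma$-invariant, and rational. Let $\Tcal$ be a set of triples $(\phi,x,r)$, each consisting of an operator with $\nu_\phi\le\eta$, a point of $\Bcal$, and a real number $r>0$. Assume the following for all $(\phi,x,r)\in\Tcal$.
\begin{enumerate}
\item[(a)] One has $m_{\phi,\eta}(x)>0$.
\item[(b)] For every apartment $A$ through $x$, there are an operator $\phi'$ that agrees with $\phi$ near $x$ and a root function $a$ on $A$ with $a(x)\ge r$, such that $(\phi',x',a(x'))\in\Tcal$ whenever $x'\in A$ and $a(x')>0$.
\end{enumerate}
Then $r\le m_{\phi,\eta}(x)$ for all $(\phi,x,r)\in\Tcal$.
\end{theorem}

\begin{proof}
Otherwise there are rational numbers $r_0>0$ and $C>1$ such that
\[
Q(\phi,x,r)=\min\{r,r_0\}-Cm_{\phi,\eta}(x)
\]
takes a positive value on $\Tcal$. By (a) we have $Q\le r_0$.

We claim that $Q$ attains its supremum. Take a triple with $Q>0$, apply (b), and maximize $\min\{a,r_0\}-Cm_{\phi',\eta}$ on a closed alcove of $A$ containing $x$. This gives a triple in $\Tcal$ whose value is at least as large. The alcove and its image under $\phi'$ lie in one apartment. So, on the standard alcove, we have maximized a minimum of affine functions whose linear parts lie in a fixed finite set of rational forms and whose constant terms have bounded denominators. All such maxima lie in one discrete subgroup of $\QQ$. This proves the claim.

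Now let $(\phi,x,r)$ maximize $Q$, and apply (b) to the apartment of Proposition~\ref{Descent}. Taking for $\beta$ the linear part of $a$, we find $x'$ near $x$ with $Q(\phi',x',a(x'))>Q(\phi,x,r)$. This is a contradiction.
\end{proof}

\section{Isogeny cutoffs}

\begin{theorem}\label{ClosedStratum}
Let $\eta\ge\nu_\phi$ be dominant and $\sigma$-invariant. If $r>0$ and $r\ge m_{\phi,\eta}(x)$, then $\nu_{h\phi}\le\eta$ for all $h\in G_{x,r}$.
\end{theorem}

\begin{proof}
Approximating $\eta$ from above, we may assume that $\eta$ is rational and that $r>m_{\phi,\eta}(x)$. The operators $h\phi$ and $\phi h$ are conjugate. It therefore suffices to apply Theorem~\ref{MaxPrinciple} to the set of all triples $(\phi,x,r)$ such that $\nu_\phi\le\eta$, and $\nu_{\phi h}\not\le\eta$ for some $h\in G_{x,r}$.

Condition (a) follows from \eqref{Mazur} for $\phi h$. For (b), write $h=h_1\cdots h_n$, where each $h_i\in G_{x,r}$ lies in the torus or in a root group of $A$. Let $i$ be minimal with $\nu_{\phi h_1\cdots h_i}\not\le\eta$. Take $\phi'=\phi h_1\cdots h_{i-1}$. Take $a=v(c)-\pair\alpha\cdot$ if $h_i=u_\alpha(c)$, and let $a$ be the level of $h_i$ if $h_i$ lies in the torus.
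\end{proof}

\begin{corollary}\label{Cutoff}
Suppose that $r>0$, that $r\ge m_\phi(x)$, and that $r>\pair{\omega_O}{\dd(x,\phi x)-\nu_\phi}$ for every break $O$ of $\nu_\phi$. Then $\nu_{h\phi}=\nu_\phi$ for all $h\in G_{x,r}$.
\end{corollary}

\begin{proof}
Put $\nu=\nu_\phi$ and $\nu'=\nu_{h\phi}$, so that $\nu'\le\nu$. Suppose that $\pair{\omega_O}{\nu-\nu'}>0$ for a break $O$. For small $\eps>0$ the vector $\eta=\nu-\eps\sum_{\alpha\in O}\alpha^\vee$ is dominant, with $\nu'\le\eta$ and $m_{h\phi,\eta}(x)\le r$. Theorem~\ref{ClosedStratum} for $h\phi$ then gives $\nu\le\eta$, which is absurd. Hence $\nu-\nu'$ is orthogonal to $\nu$, and $|\nu-\nu'|^2=-\pair{\nu'}{\nu-\nu'}\le0$.
\end{proof}

\section{Generic perturbations and the level torsion}

Fix an operator $\phi$. We drop it from the notation $P^\pm$, $U^\pm$, $M$, and put $m=m_\phi(0)$ and $x_j=\phi^j(0)$ for $j\in\ZZ$.

\subsection{The generic perturbation}\label{Generic}

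Let $r>m$ be rational. After extending $E$, we have $r=v(\varpi)$ for some $\varpi$ fixed by $\sigma$. Let $(\chi_i)$ be a basis of $X_*(T)$. For a tuple $s$ of $\dim G$ variables put
\[
h(s)=\prod_{\alpha<0}u_\alpha(\varpi s^{(\alpha)})\prod_i\chi_i(1+\varpi s^{(i)})\prod_{\alpha>0}u_\alpha(\varpi s^{(\alpha)}).
\]
This parametrizes $G_{0,r}$ by $O_E^{\dim G}$. Let $\Rcal$ be the completion, for the Gauss norm, of the polynomial ring over $E$ in independent tuples $s_j$, $j\in\ZZ$. Let $E'$ be its completed fraction field, and put $\sigma(s_j)=s_{j+1}$. Then $E'$ is a field as in Section~\ref{Setting}. Define
\[
h_j=\phi^j(h(s_0))\in G(\Rcal),\qquad\phi'=h_0\phi .
\]
The element $h_j$ involves only $s_j$, and $\phi'^{\,n}=h_0\cdots h_{n-1}\phi^n$. Corollary~\ref{Cutoff} over $E'$ shows that $\nu_{\phi'}=\nu_\phi$.

Give $\bigwedge^{\dim U^+}\gfr$ the norm attached to a straight point of $\phi$. This space is the orthogonal sum of the line $\det\operatorname{Lie}U^+$ and a $\phi$-stable hyperplane. On the line, $\phi$ multiplies norms by a number $\rho$ that depends only on $\nu_\phi$. On the hyperplane it has operator norm $\rho_1<\rho$. Let $\pi$ be the projection to the line, and put $\Delta(g)=\operatorname{tr}(\pi g)$. By the Bruhat decomposition, $\Delta$ is invertible exactly on the big cell $U^-MU^+$.

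\begin{lemma}\label{BigCell}
One has $|\Delta(h_0\cdots h_{n-1})-1|<1$ for all $n$.
\end{lemma}

\begin{proof}
Put $g=h_0\cdots h_{n-1}$. The constant term of $\Delta(g)$ is $1$, and $r$ may be decreased slightly. It therefore suffices to prove $|\Delta(g)|\le1$.

Suppose not. Let $B$ be the operator norm of $g$, and choose $l\ge n$ with $B^2\rho_1^l<\rho^l$. If $\|X\|\le B\|\pi X\|$, then $X'=g\phi^lX$ satisfies
\[
\|\pi X'\|=|\Delta(g)|\,\rho^l\,\|\pi X\|,\qquad\|X'\|\le B\|\pi X'\|.
\]
So $(g\phi^l)^i$ has norm at least $|\Delta(g)|^i\rho^{li}$. But its matrix arises from that of $\phi'^{\,li}$ by setting some variables equal to zero. Since $\nu_{\phi'}=\nu_\phi$, its norm is $O(\rho^{li})$. This is a contradiction.
\end{proof}

\begin{lemma}\label{Convergence}
Let $\psi=\phi'$, or let $\psi=h\phi$ with $h\in G_{0,r}$. Then $P^\pm_\psi$ is opposite to $P^\mp$, and $\psi^{\pm n}P^\pm$ converges to $P^\pm_\psi$ as $n\to\infty$.
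\end{lemma}

\begin{proof}
Let $X$ span the image of $\pi$, and let $\pi_\psi$ be the projection attached to $\psi$. Lemma~\ref{BigCell} gives $\|\pi\psi^nX\|=\rho^n\|X\|$, whereas $\|\psi^n(1-\pi_\psi)X\|=o(\rho^n)$. Hence $\pi_\psi\pi\ne0$ and $\pi\pi_\psi\ne0$, which is the first assertion. Thus $P^\pm$ is conjugate to $P_\psi^\pm$ by an element of $U_\psi^\mp$, and this group is contracted by $\psi^{\pm1}$.
\end{proof}

\subsection{A bound for the level torsion}

Write $X=X_-+X_0+X_+$ for the decomposition of $X\in\gfr(E)$ given by $U^-$, $M$, and $U^+$. For $\mathrm{GL}_h$ the next statement bounds the level torsion of \cite{Va2}.

\begin{proposition}\label{LevelTorsion}
Let $X\in\gfr(O_E)$. Then $v_{x_j}(X_0)\ge-2m$ for all $j$. Moreover $v_{x_j}(X_+)\ge-2m$ for $j\ge0$, and $v_{x_j}(X_-)\ge-2m$ for $j\le0$.
\end{proposition}

\begin{proof}
We work in the building over $E'$. Let $\partial$ be the derivative with respect to one coordinate of $s_0$. It satisfies $v(\partial c)\ge v(c)$ for $c\in E'$. The formula $Z|g=\Ad(g)^{-1}Z-g^{-1}\partial g$ defines a right action of $G(E')$ on $\gfr(E')$. Put
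\[
f_Z(gx)=\max\{0,-v_x(Z|g)\}\qquad(g\in G(E'),\ x\in V).
\]
This is a well-defined function on the building, because $v_x(g^{-1}\partial g)\ge0$ if $g$ lies in $G_{x,0}$ or normalizes $T$. On each apartment it is a maximum of finitely many root functions. For all points $x$ we have
\begin{equation}\label{Difference}
v_x(Z-Z')\ge-\max\{f_Z(x),f_{Z'}(x)\}.
\end{equation}

Call a point \emph{constant} if it lies in $gV$ for some $g$ with $\partial g=0$. The function $f_0$ vanishes at constant points. For $Y=(\partial h_0)h_0^{-1}$ we have $f_Y(h_0x)=f_0(x)$. Let $Y=Y'_-+Y'_0+Y'_+$ be the decomposition attached to $\phi'$.

We claim that $f_Z(y)=0$ if $Z\in\{Y'_-,Y'_-+Y'_0\}$ and $m_{\phi'}(y)=0$. Let $e$ be the order of $\sigma$ on $V$. By \eqref{Mazur} and the triangle inequality, $\dd(y,\phi'^{\,e}y)\le e\nu_{\phi'}$. So $y$ is straight for $\phi'^{\,e}$. The points $y_j=\phi'^{\,ej}y$ thus lie in one apartment $gV$, whose torus is contained in $M_{\phi'}$.

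Since stabilizers are open, $y\in g'V$ for some $g'$ that involves only finitely many variables. Hence $y_j$ is constant for $j\ll0$, and $h_0^{-1}y_j$ is constant for $j\gg0$. Put $D=(\partial g)g^{-1}$, so that $f_Z(x)=\max\{0,-v_x(Z-D)\}$ on $gV$. From $f_0(y_j)=0$ for $j\ll0$ we get $D'_+=0$ and $v_y(D'_0)\ge0$. From $f_Y(y_j)=0$ for $j\gg0$ we get $Y'_-=D'_-$ and $v_y(Y'_0-D'_0)\ge0$. As $Z-D$ equals $-D'_0$ or $Y'_0-D'_0$, the claim follows.

Apply Theorem~\ref{MaxPrinciple} with $\eta=\nu_{\phi'}$ to the triples $(\phi',x,r')$ with $0<r'\le f_Z(x)$. Here $\nu_{\phi'}$ is rational, because $\pair{\omega_O}{\nu_{\phi'}}$ is the minimum of a rational piecewise affine function on a closed alcove containing a straight point. We obtain $f_Z\le m_{\phi'}$ for both choices of $Z$.

At the points $x'_j=\phi'^{\,j}(0)$ we have $m_{\phi'}=m$. Moreover $f_0(x'_j)=0$ for $j\le0$, and $f_Y(x'_j)=0$ for $j\ge0$. So \eqref{Difference} gives
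\begin{equation}\label{GenericBound}
v_{x'_j}(Y'_0)\ge-m\ \text{ for all }j,\qquad v_{x'_j}(Y'_\pm)\ge-m\ \text{ for }\pm j\ge0 .
\end{equation}

It remains to specialize. By Lemma~\ref{BigCell}, the parabolic subgroups $\phi'^{\,n}P^+$ and $\phi'^{\,-n}P^-$ are opposite over $\Rcal$. They define a decomposition of $\gfr(\Rcal)$, which at $s=0$ is the one attached to $\phi$. By Lemma~\ref{Convergence} these decompositions converge to the one attached to $\phi'$. Hence $Y'_-,Y'_0,Y'_+$ lie in $\gfr(\Rcal)$, and their values at $s=0$ are the components of $Y(0)$.

As $\partial$ varies, $Y(0)$ runs through a basis of $\varpi\gfr(O_E)$. Evaluation at $s=0$ commutes with $\sigma$ and does not increase norms. So \eqref{GenericBound} gives the proposition with $m+r$ in place of $2m$. Now let $r$ tend to $m$.
\end{proof}

\section{Isomorphism numbers}

Until Section~\ref{SecUpper} we keep the notation of the previous section, with $E=L$ and $v(z)=1$.

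\subsection{Lifting to residue characteristic zero}

Let $\Lambda=W(k)$ if $F$ has characteristic $p$, and let $\Lambda=O_L$ otherwise. Put
\[
A=\Lambda[\![t]\!],\qquad B=A[1/t],\qquad\tilde E=\Lambda[1/p](\!(t)\!).
\]
Let $\sigma$ act on these rings by the $q$-Frobenius of $\Lambda$, fixing $t$. Then $t\mapsto z$ defines equivariant surjections $A\to O_L$ and $B\to L$. Such two-dimensional bases are familiar from \cite{PZ}.

\begin{lemma}\label{Lift}
The operator $\phi$ has a lift $\tilde\phi\in G^\ad(B)\sigma$ such that, over $\tilde E$, one has $m_{\tilde\phi}(0)=m$, and the groups $P^\pm_{\tilde\phi}$ come from opposite parabolic subgroups over $B$ that lift $P^\pm_\phi$.
\end{lemma}

\begin{proof}
We may assume that $G$ is adjoint. Let $I\subseteq G(O_L)$ be the standard Iwahori subgroup. Choose representatives $\dot w\in G(\ZZ[t^{\pm1}])$ of the extended affine Weyl group.

The pair $(M_\phi,\phi)$ descends to a reductive group over $F$. By unramified descent \cite{BT}, we have $\phi=g^{-1}\phi_0g$, where $\phi_0$ normalizes $T$ and an Iwahori subgroup $I_M\supseteq T(O_L)$ of $M_{\phi_0}$. Let $\Gamma=U^-_{\phi_0}(L)I_M$. Then $G(L)$ is the disjoint union of the sets $\Gamma\dot wI$, by the Iwasawa and Bruhat decompositions, cf.\ \cite[11.2]{GHKR}. Decompose $g$ accordingly. After conjugating $\phi$ by an element of $I$ and $\phi_0$ by some $\dot w$, we may assume that $\phi=\gamma\dot\tau\sigma$ with $\gamma\in\Gamma$ and $\dot\tau\sigma\in T(O_L)\phi_0$.

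The groups $I$ and $\Gamma$ are generated by $T(O_L)$ and certain affine root groups $u_\alpha(z^nO_L)$. Let $\tilde I,\tilde\Gamma\subseteq G(B)$ be generated by $T(A)$ and the corresponding groups $u_\alpha(t^nA)$. They surject onto $I$ and $\Gamma$.

We claim that each $g\in I\dot wI$ has a lift which lies in the Iwahori double coset of $w$ over $\tilde E$ and in some set $\tilde\Gamma\dot\tau'\tilde I$. This is clear if $w$ has length zero. Otherwise let $w=w's>w'$, where $s$ is the reflection in a simple affine root $a$. By induction we can write $g\in g'u_a(c)\dot sI$, where $g'$ has a lift $\tilde\gamma\dot\tau'$ as in the claim for $w'$, and where $c$ is zero or a unit. Lift $c$ to an element $\tilde c\in A$ that is zero or a unit.

If $c=0$, or if the root group of $\tau'a$ lies in $\Gamma$, then $\dot\tau'u_a(\tilde c)\dot s\in\tilde\Gamma\dot\tau'\dot s$. Otherwise the root group of $-\tau'a$ lies in $\Gamma$. Then the relation $u_a(\tilde c)\dot s\in u_{-a}(\pm\tilde c^{-1})\tilde I$ shows that $\dot\tau'u_a(\tilde c)\dot s\in\tilde\Gamma\dot\tau'\tilde I$. This proves the claim.

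Apply the claim to $\gamma\dot\tau$. We get a lift in $\tilde\gamma_1\dot\tau\tilde I$ with $\tilde\gamma_1\in\tilde\Gamma$. Its reduction $\gamma_1$ satisfies $\gamma_1^{-1}\gamma\in\Gamma\cap\dot\tau I\dot\tau^{-1}$. This intersection is generated by $T(O_L)$ and affine root groups, so $\gamma_1^{-1}\gamma$ lifts to some $\tilde\gamma_2\in\tilde\Gamma\cap\dot\tau\tilde I\dot\tau^{-1}$. Then $\tilde\phi=\tilde\gamma_1\tilde\gamma_2\dot\tau\sigma$ lifts $\phi$, and $\dd(0,\tilde\phi0)=\dd(0,\phi0)$.

Finally write $\tilde\phi=u\psi$, where $u\in U^-_{\phi_0}(B)$ and $\psi=l\dot\tau\sigma$, and $l$ is a product of lifted generators of $I_M$. The operator $\dot\tau\sigma$ has an axis or fixed point in $V$ that is fixed pointwise by $I_M$, and hence by $l$. So $\psi$ and its reduction have the same Newton point and the same parabolic subgroups as $\phi_0$. The product $g=u\,\psi(u)\,\psi^2(u)\cdots$ converges $t$-adically in $U^-_{\phi_0}(B)$, and $\tilde\phi=g\psi g^{-1}$. The lemma follows.
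\end{proof}

\subsection{Rigidity of the orbit}

Put $N=\max\{1,\lfloor2m\rfloor\}$, and note that $N>m$.

\begin{proposition}\label{Shadow}
Let $i\ge0$. For $j\in\ZZ$ let $h_j\in G_{x_j,N+i}$, with $h_j=1$ for almost all $j$. Then the ordered product $\prod_jh_j$ has the form $u^-lu^+$ with $u^\pm\in U^\pm(L)$ and $l\in M(L)$. For $g\in\{u^-,u^-l\}$ and all $j$ one has
\[
g^{-1}\prod_{j'<j}h_{j'}\in G_{x_j,i}.
\]
In particular $l\in G_{x_j,i}$ for all $j$.
\end{proposition}

\begin{proof}
Choose $a\le b$ with $h_j=1$ outside $[a,b]$. For $j\in[a,b]$ replace $h_j$ by the generic element of Section~\ref{Generic}, with $\varpi=z^N$. By Lemma~\ref{BigCell} the decomposition exists over $\Rcal$. It suffices to show that $\phi^{-j}(g^{-1}\prod_{j'<j}h_{j'})$ is given by power series with integral coefficients, since its value at $s=0$ is $1$.

By Lemma~\ref{Lift} these series are the reductions of the corresponding series for $\tilde\phi$ and $\varpi=t^N$, which have coefficients in $B$. As $B\cap O_{\tilde E}=A$, we may prove integrality over $\tilde E$.

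Let $(\mathfrak q^-,\mathfrak q^+)$ be the Lie algebras of $(U_{\tilde\phi}^-,P_{\tilde\phi}^+)$ or of $(P_{\tilde\phi}^-,U_{\tilde\phi}^+)$, according to the choice of $g$. Put $\gfr_j=\tilde\phi^j\gfr(O_{\tilde E})$. Let $\mathfrak b$ be the module of sequences $(X_j)\in\prod_{j\in\ZZ}\gfr_j$ such that $X_a\in\mathfrak q^-$, $X_{b+1}\in\mathfrak q^+$, and $X_{j+1}-X_j$ lies in $t^N\gfr_j$ and vanishes for $j\notin[a,b]$. Taking differences gives a map
\begin{equation}\label{Differences}
\mathfrak b\longrightarrow\bigoplus_{j=a}^bt^N\gfr_j .
\end{equation}
It is injective because $\mathfrak q^-\cap\mathfrak q^+=0$. To see that it is surjective, let $Y\in t^N\gfr_n$ have components $Y^\pm\in\mathfrak q^\pm$. Take $X_j=-Y^-$ for $j\le n$ and $X_j=Y^+$ for $j>n$. Then $X_j\in\gfr_j$ by Proposition~\ref{LevelTorsion}, because the valuations in question are integers.

Since $O_{\tilde E}$ is a $\QQ$-algebra, the formal exponential of $\gfr_j$ is integral. As $X_j\equiv X_{j+1}$ modulo $t^N\gfr_j$, the equations
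\[
h_j=\exp(X_j)^{-1}\exp(X_{j+1})\qquad(a\le j\le b)
\]
express $s_a,\dots,s_b$ as integral formal power series on $\mathfrak b$. Their linear part is the isomorphism \eqref{Differences}. So the $X_j$ are in turn integral power series in $s_a,\dots,s_b$. Now $\prod_jh_j=\exp(X_a)^{-1}\exp(X_{b+1})$. Hence $g=\exp(X_a)^{-1}$ and $g^{-1}\prod_{j'<j}h_{j'}=\exp(X_j)$, which is integral at $\tilde\phi^j(0)$.
\end{proof}

\subsection{The upper bounds}\label{SecUpper}

Now let $G$, $\Gcal$, $x$, $b$, and $m$ be as in Theorem~\ref{ThmB}, and let $\phi=b\sigma$. If $\Gcal$ is reductive, then $x$ is its hyperspecial vertex, and $\dd(x,\phi x)=\mu$ for $b\in Kz^\mu K$.

\begin{theorem}\label{Upper}
\begin{enumerate}
\item If $N\ge\max\{1,m\}$ is an integer with $N>\lambda_O$ for all breaks $O$, then $c(b)\le N$.
\item One has $n(b)\le\max\{1,\lceil2m\rceil\}$.
\item Let $\Gcal$ be reductive, $N=\max\{1,\lfloor2m\rfloor\}$, and $i\ge0$. Then every element of $K_{N+i}b$ is $K_i$-$\sigma$-conjugate to $b$.
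\end{enumerate}
\end{theorem}

\begin{proof}
Choose a finite Galois extension of $F$ that splits $G$ and makes $x$ special, and let $L'$ be its compositum with $L$. If $\Gcal$ is reductive, take $L'=L$. The chosen lift of Frobenius acts on $L'$, and $L'$ is unramified over its fixed field. So the previous results apply over $L'$, with origin $x$.

Normalize the valuation by $v(z)=1$. The bounded group $K$ fixes $x$, so $K\subseteq G(L')_{x,0}$. Since $\Gcal$ is smooth and $k$ is algebraically closed, this inclusion comes from a morphism of group schemes over $O_{L'}$. Thus $K_N\subseteq G(L')_{x,N}$.

Recall that $K$ consists of the elements of $G(L)$ that fix $x$ and have trivial Kottwitz invariant \cite{HR}, and that a $\sigma$-conjugacy class is determined by its Kottwitz invariant and its Newton point in $V$ \cite{Ko}. Hence (1) follows from Corollary~\ref{Cutoff}.

We prove (2) and (3) together, putting $N=\max\{1,\lceil2m\rceil\}$ and $i=0$ in case (2). Proposition~\ref{Shadow} holds with $\phi^j(K_{N+i})$ and $\phi^j(K_i)$ in place of $G_{x_j,N+i}$ and $G_{x_j,i}$. Indeed, in case (2) we apply it over $L'$, using that $eN\ge\max\{1,\lfloor2em\rfloor\}$ for the ramification index $e$. The groups $P^\pm$ are defined over $L$, so $u^\pm$ and $l$ lie in $G(L)$. They have trivial Kottwitz invariant, because the $u^\pm$ and the $h_j$ do.

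Let $H\subseteq M(L)$ be the closure of the group generated by all the elements $l$ that arise in this way. It is $\phi$-stable and lies in $\phi^j(K_i)$ for all $j$. We claim that the map $g\mapsto g\phi(g)^{-1}$ is surjective on $H$.

The pair $(M,\phi)$ descends to $F$. In a faithful representation over $F$, choose an $O_L$-lattice stable under $H$ and $\phi$. Parametrize $K_{N+i}$ by a polydisc, using coordinates along the unit section of $\Gcal$. By Lemma~\ref{BigCell} all values of the convergent power series $\Delta(\prod h_j)$ are congruent to $1$, so this series is a unit. The matrix entries of $l$ are therefore convergent power series, and they are integral because their values are.

So the image of $H$ modulo $z^n$ is generated by images of irreducible perfect varieties containing $1$. It is thus a connected algebraic group. By Lang's theorem our map is surjective on it, with finite fibers. The claim follows by passing to the limit.

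Now let $h\in K_{N+i}$. Put $h_j=\phi^j(h)$ and write $h_0\cdots h_{n-1}=u_n^-l_nu_n^+$. Then $(h\phi)^nP^+$ is the conjugate of $P^+$ by $u_n^-$. By Lemma~\ref{Convergence} the $u_n^-$ converge to some $u\in U^-(L)$. Hence
\[
g_j:=u^{-1}h_0\cdots h_{j-1}\in\phi^j(K_i)\qquad\text{for all }j\ge0 .
\]
In particular $u\in K_i$. The element $h'=u^{-1}h\phi(u)$ equals $g_{j}\phi(g_{j-1})^{-1}$, so it lies in $\phi^j(K_i)$ for all $j\ge1$. It is also the limit of
\[
(u_{n+1}^-)^{-1}h\,\phi(u_n^-)=l_{n+1}u_{n+1}^+\,\phi(l_nu_n^+)^{-1}.
\]
So $h'$ lies in $P^+(L)$, and its Levi component lies in $H$. By the claim there is $g\in H$ with $h''=g^{-1}h'\phi(g)\in U^+(L)$. We still have $h''\in\phi^j(K_i)$ for $j\ge1$. The product $g'=\phi^{-1}(h'')^{-1}\phi^{-2}(h'')^{-1}\cdots$ therefore converges in $K_i$, and $g'^{-1}h''\phi(g')=1$. Altogether $(ugg')^{-1}hb\,\sigma(ugg')=b$.
\end{proof}

\section{Optimality on every Newton stratum}

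In this section $\Gcal$ is reductive, and $\mu$, $[b_0]$, $\nu$, $m$ are as in Theorem~\ref{ThmA}. We fix a pinning over $O_F$, so that $K=G_{0,0}$.

\begin{theorem}\label{Lower}
Each of the two values in Theorem~\ref{ThmA} is attained on $[b_0]\cap Kz^\mu K$.
\end{theorem}

We first introduce the elements that will be used, and then the curves of isogenies between them.

\subsection{The cross-section}

Let $M$ be the standard Levi subgroup centralizing $\nu$. Let $N^+$ be the unipotent radical of its standard parabolic subgroup, and let $N^-$ be the opposite group. Number the orbits $O_1,\dots,O_l$, and write $\omega_i$ and $\lambda_i$ accordingly. If $O_i$ is a break, then $\lambda_i\in\ZZ$. Indeed, $[b_0]$ comes from a basic class of $M$, so $\pair{\omega_i}\nu=\pair{\omega_i}{\mu'}$ for a cocharacter $\mu'$ congruent to $\mu$ modulo coroots and $(1-\sigma)X_*(T)$.

Choose $\alpha_i\in O_i$, using only one component from each $\sigma$-orbit of components of the Dynkin diagram of $M$. Let $s_i$ be the reflection in $\alpha_i$, let $\dot s_i$ be the image of $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, and put
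\[
w=s_1\cdots s_l\sigma,\qquad\delta_i=\sigma^{-1}s_l\cdots s_{i+1}\alpha_i=\omega_i-w^{-1}\omega_i .
\]
The $\delta_i$ are the positive roots that $w$ makes negative. They are linearly independent, so their root groups commute. A vector fixed by $w$ is orthogonal to all $\delta_i$. It is then $\sigma$-invariant and orthogonal to all $\alpha_i$, hence zero. So there is a unique $y\in V$ with $\mu+wy=y+\nu$, and it satisfies $\pair{\delta_i}y=\lambda_i$.

For $a\in O_L^l$ put $g_i=\dot s_iu_{\alpha_i}(a_i)$ and
\[
b_a=z^\mu g_1\cdots g_l,\qquad\phi_a=b_a\sigma=z^\mu\dot s_1\cdots\dot s_l\,\sigma\prod_iu_{\delta_i}(\pm\sigma^{-1}a_i).
\]
Call $a$ \emph{admissible} if $v(a_i)\ge\lambda_i$ for all $i$, with equality at the breaks. The description of Newton strata on such cross-sections is due to Nie \cite{Ni2}. We need the following more precise form.

\begin{lemma}\label{Slice}
One has $b_a\in[b_0]$ if and only if $a$ is admissible. In this case $y$ is straight for $\phi_a$, with $\phi_ay=y+\nu$, and
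\[
\phi_a=n_a^+\psi_an_a^-,\qquad\psi_a=z^\mu g'_1\cdots g'_l\sigma .
\]
Here $g'_i=\alpha_i^\vee(-a_i^{-1})$ at breaks and $g'_i=g_i$ otherwise. The elements $n_a^\pm\in N^\pm(L)$ fix the segment $[y,y+\nu]$.
\end{lemma}

\begin{proof}
Let $a$ be admissible. We show by induction that $g_1\cdots g_i\in N^+g_1'\cdots g_i'N^-$. If $O_i$ is not a break, then $g_i\in M$ normalizes $N^-$. At a break we have
\[
g_i=u_{\alpha_i}(-a_i^{-1})\,g_i'\,u_{-\alpha_i}(a_i^{-1}).
\]
Conjugation by $g_1\cdots g_{i-1}$ keeps the first factor in $N^+$, since this element lies in a standard Levi subgroup not involving $\alpha_i$. This gives the decomposition.

After a ramified extension we may conjugate by $z^y\in T^{\ad}$. This replaces $y$ by $0$, $\mu$ by $\nu$, and $a_i$ by $z^{-\lambda_i}a_i$. The whole computation then becomes integral. So $n_a^+$ fixes $y+t\nu$ for $t\le1$, $n_a^-$ fixes $y+t\nu$ for $t\ge0$, and $\psi_a$ translates $y+\mathbb R\nu$ by $\nu$. Hence $\phi_ay=y+\nu$ is the midpoint of $y$ and $\phi_a^2y=n_a^+(y+2\nu)$. Thus $y$ is straight and $\nu_{\phi_a}=\nu$. The Kottwitz invariant is that of $z^\mu$, so $b_a\in[b_0]$.

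For arbitrary $a$, minimize $\sum_i\pair{\omega_i}{\nu'}$ over all dominant $\sigma$-invariant $\nu'$ with $\pair{\omega_i}{\mu-\nu'}\le v(a_i)$ for all $i$. There is a rational minimizer $\nu'$, and equality holds at its breaks. By the above, $\nu_{\phi_a}=\nu'$. This gives the converse.
\end{proof}

Let $a^\circ$ be the admissible tuple with $a_i^\circ=z^{\lambda_i}$ at breaks and $a_i^\circ=0$ otherwise. Suppose that $N<\lambda_i$ for some $i$, or that $N=\lambda_i$ at a break. Then $a^\circ$ is congruent modulo $z^N$ to a tuple that is not admissible, so $c(b_{a^\circ})>N$. This proves Theorem~\ref{Lower} for the isogeny cutoff.

\subsection{Curves of isogenies}

Elements that are $K$-$\sigma$-conjugate remain so in $G^\ad$. We will only compare elements $b_a$, so we may now assume that $G$ is adjoint.

For rational $\eps\ge0$ put $\Pcal_\eps=G_{y,\eps}\cap G_{y+\nu,\eps}$, and let $y'=y+\nu/\sqrt2$. For $g\in\Pcal_\eps$ let $\bar g$ be its class in
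\[
\mathsf M_\eps:=G_{y',\eps}/G_{y',\eps+}=M_{y,\eps}/M_{y,\eps+}.
\]
This is also the class of the middle factor of $g\in N^+MN^-$. The group $\mathsf M_0$ is reductive. For $\eps>0$ the $\mathsf M_\eps$ are vector spaces, and commutators induce the Lie bracket between them. For admissible $a$, the operator $\psi_a$ acts on each $\mathsf M_\eps$ as a $q$-Frobenius.

Fix an admissible $a$, and drop it from the notation. Let $J\subseteq G(L)$ be the centralizer of $\phi$. Let $n\ge\lambda_i$ be an integer, with $n>\lambda_i$ if $O_i$ is a break. Put $\eps=n-\lambda_i$ and $h(s)=u_{\delta_i}(z^n[s])$ for $s\in k$. Then $\phi h(s)$ again comes from an admissible tuple.

\begin{lemma}\label{Curve}
The pairs $(s,g)\in k\times\Pcal_\eps$ with $g^{-1}\phi g=\phi h(s)$ are the $k$-points of an inverse limit of surjective finite \'etale covers of the perfect affine line. Let $C(\phi,h)$ be the connected component of $(0,1)$. If all $\phi h(s)$ are $K$-conjugate to $\phi$, then $g\in K$ on $C(\phi,h)$.
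\end{lemma}

\begin{proof}
Let $h\in G_{y,\eps}$. If $\eps=0$, assume that $y$ is straight for $\phi h$. Then $h=h_-h_0h_+$ with factors in $G_{y,\eps}$ that lie in $U^-_\phi$, $M_\phi$, and $U_\phi^+$. For $\eps=0$ this holds because the directions from $y$ to $\phi y$ and to $h^{-1}\phi^{-1}y$ are opposite.

The elements $\phi(h_-)$ and $\phi^{-1}(h_+)$ lie in $G_{y,\eps+}$. Together with Lang's theorem for $M_\phi$, this shows that $\phi h$ is $G_{y,\eps}$-conjugate to an element of $\phi G_{y,\eps+}$. Iterating, we obtain $g\in G_{y,\eps}$ with $g^{-1}\phi g=\phi h$. Then $g=\phi(gh^{-1})$, so $g\in\Pcal_\eps$.

For $r\gg0$, let $\Pcal_\eps/\Pcal_r$ act on $\phi G_{y,\eps}/G_{y,r}$ by conjugation. By the above, applied to $r$, the stabilizer of $\phi$ is the image of the compact group $J\cap\Pcal_\eps$, so it is finite. The orbit contains all $\phi h(s)$. Pulling back the orbit maps gives the covers.

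Under the last hypothesis $g\in JK$. So $g\cdot0$ lies in a bounded subset of $J\cdot0$, which is finite. Hence $g\cdot0$ is constant on $C(\phi,h)$.
\end{proof}

Suppose that $\delta_i$ is a root of $M$. Comparing middle factors in the equation $(n^+)^{-1}gn^+=\psi\bigl(n^-gh^{-1}(n^-)^{-1}\bigr)$ gives
\begin{equation}\label{Lang}
\bar g=\psi\bigl(\bar g\,\bar h(s)^{-1}\bigr)\qquad\text{on }C(\phi,h).
\end{equation}
By Lang's theorem, \eqref{Lang} defines a finite \'etale cover of the affine line. Thus $C(\phi,h)$ surjects onto its component through $(0,1)$. The formal branch at this point is
\begin{equation}\label{Branch}
\bar g^{-1}=\psi(\bar h(s))\,\psi^2(\bar h(s))\cdots\in\mathsf M_\eps(k[\![s]\!]).
\end{equation}
For $\eps>0$ we have $\bar h(s)=sY$ for a root vector $Y$, and the branch is $\bar g=-\sum_{j\ge1}s^{q^j}\psi^jY$. So a linear form that kills $\bar g$ on $C(\phi,h)$ kills $\psi^jY$ for all $j\ge1$.

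\subsection{The lower bound for isomorphism numbers}

\begin{proof}[Proof of Theorem~\ref{Lower}]
We may assume that $N:=\lfloor2m\rfloor-1$ is positive. Suppose that $n(b_a)\le N$ for all admissible $a$. Then also $c(b_{a^\circ})\le N$. So $e:=N-m\ge0$, and $e>0$ if $m$ is attained at a break.

Choose $i$ with $\lambda_i=m$, at a break if possible. Put $\delta=\delta_i$ and $h(s)=u_\delta(z^N[s])$. By Lemma~\ref{Curve} we have $g\in K$ on $C(\phi_a,h)$ for all admissible $a$. We write $\phi,\psi,n^\pm$ for the objects attached to $a^\circ$.

For $m>1$, let $\ell$ be the linear form on $G_{y,m-1}/G_{y,(m-1)+}$ that reads off the coefficient $c\in k$ of $u_{-\delta}(z^{-1}[c])$. It vanishes on the classes of elements of $K$. If $\delta$ is a root of $M$, it restricts to $\mathsf M_{m-1}$, and $\ell(\bar g)=0$ for $g\in K\cap\Pcal_{m-1}$. We now derive a contradiction in each of five cases.

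\smallskip
\emph{Case 1: $O_i$ is a break.} Then $e=m-1>0$. Number the orbits so that $i=l$. Then $\delta=\sigma^{-1}\alpha_l$ is simple. Write $\phi h(s)=n_s^+\psi_sn_s^-$ as in Lemma~\ref{Slice}. The proof of that lemma shows that
\[
\psi_s=\psi\,\delta^\vee(1+z^e[s])^{-1},\qquad(n^\pm)^{-1}n_s^\pm\in\Pcal_e,
\]
and that the $(-\delta)$-coordinate of $n_s^-$ is $z^{-m}(1+z^e[s])^{-1}$. Hence $\ell\bigl((n^-)^{-1}n_s^-\bigr)=-s$.

For $(s,g)\in C(\phi,h)$ put $g_1=n^-g(n_s^-)^{-1}\in\Pcal_e$. Then
\[
(n^+)^{-1}gn_s^+=\psi\bigl(g_1\,\delta^\vee(1+z^e[s])\bigr).
\]
This has two consequences. First, $\bar g=\psi(\bar g+s\delta^\vee)$. So $\bar g\equiv0$ modulo $s^q$ on the formal branch at the origin. Second, $g_1\in G_{y-\nu,e}\cap G_{y+\nu,e}$. So the class of $g_1$ in $G_{y,e}/G_{y,e+}$ is $\bar g$. Applying $\ell$ to $g=(n^-)^{-1}g_1n^-\cdot(n^-)^{-1}n_s^-\in K$, we get $s=\ell(\Ad(n^-)^{-1}\bar g)$. This contradicts the first consequence.

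\smallskip
In the remaining cases $m$ is not attained at a break, and we number the breaks first. Then $\psi$ normalizes $T$, and its linear part $w_M$ is a twisted Coxeter element of $M$. The $\delta_j$ belonging to non-breaks are the positive roots of $M$ that $w_M$ makes negative. They satisfy $\delta_j=(1-w_M^{-1})\omega_j^M$, where $\omega^M_j$ is the analogue of $\omega_j$ for $M$. Every $w_M$-orbit of roots of $M$ has sum zero, so it contains some $\delta_j$. Since $\psi y=y+\nu$, the class of $\pair\alpha y$ modulo $\ZZ$ is constant on such an orbit.

\smallskip
\emph{Case 2: $e=0$.} Then $m=1$. The image of $K\cap\Pcal_0$ in $\mathsf M_0$ lies in the parabolic subgroup $\mathsf Q$ whose roots satisfy $\pair\alpha y\ge0$. So the product \eqref{Branch} lies in $\mathsf Q(k[\![s]\!])$. As $\pair\delta y=1$, there is a least $j\ge1$ with $\pair{w_M^j\delta}y<0$. The first $j-1$ factors of \eqref{Branch} lie in $\mathsf Q$, hence so does the product of the others. Its term of order $s^{q^j}$ is a root vector for $w_M^j\delta$, which is a contradiction.

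\smallskip
\emph{Case 3: $e>0$, and $O_i$ is stable under the opposition involution of $M$.} The root $-\delta$ lies in the orbit of some $\delta_j$. Applying $(1-w_M^{-1})^{-1}$ shows that $-\omega_i^M$ is conjugate to $\omega^M_j$ under the Weyl group of $M$, so $j=i$. It follows that $2m\in\ZZ$, so $e=m-1$. Then $\ell$ kills $\psi^nY$ for all $n\ge1$, although one of these is a root vector for $-\delta$.

\smallskip
If $O_i$ is not stable, it meets $d$ components of the diagram of $M$, which have type $A$, $D_{2n+1}$, or $E_6$, and $\sigma^d$ acts trivially on them. The $\sigma$-average of $\mu-\nu$ is dominant for $M$, and all $\lambda_j$ are non-negative. So on such a component the vector $(\lambda_j)$ is a non-negative combination of columns of the inverse Cartan matrix. In types $D_{2n+1}$ and $E_6$, each column is at least as large at the trivalent node as at any node moved by the opposition involution. There we can change $i$ and apply Case 3.

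We are left with type $A_{d'-1}$, where $w_M^d$ acts on each component as a Coxeter element. Write the roots of the component containing $\delta$ as $\epsilon_a-\epsilon_b$ with $a,b\in\ZZ/d'$, in such a way that $w_M^d$ adds $1$ to the indices and $\delta=\epsilon_0-\epsilon_a$. By the argument of Case 3 we may assume $2a\ne0$. Then
\begin{equation}\label{Triangle}
-\delta=(\epsilon_a-\epsilon_{2a})+(\epsilon_{2a}-\epsilon_0).
\end{equation}
The first summand lies in the orbit of $\delta$, and the second in the orbit of some $\delta_{i'}$. Thus $\lambda_{i'}\equiv-2m$ modulo $\ZZ$. So $f=\lceil\lambda_{i'}\rceil-\lambda_{i'}$ satisfies $e+f=m-1$. For $t\in k$ put
\[
h'(t)=u_{\delta_{i'}}\bigl(z^{\lceil\lambda_{i'}\rceil}[t]\bigr),\qquad\phi_t=\phi h'(t),\qquad\psi_t=\psi h'(t).
\]

\smallskip
\emph{Case 4: $e>0$ and $f=0$.} The curve $C(\phi_t,h)$ shows that $\ell(\psi_t^jY)=0$ for all $t$ and all $j\ge1$. Choose $j\ge dd'$ with $w_M^j\delta=\epsilon_a-\epsilon_{2a}$. We have $\psi_t^jY=\Ad(g)\psi^jY$ for $g=\psi(\bar h'(t))\cdots\psi^j(\bar h'(t))$. On our component, $g$ acts as a product of elementary $d'\times d'$ matrices. Their entries are non-zero multiples of the powers $t^{q^n}$ with $d\mid n$ and $1\le n\le j$.

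Up to a non-zero constant, $\ell(\psi_t^jY)$ equals $g_{a,a}\,(g^{-1})_{2a,0}$. The first factor is a polynomial in $t$ with constant term $1$. The second contains the monomial $t^{q^n}$ if $w_M^n\delta_{i'}=\epsilon_{2a}-\epsilon_0$, and such an $n\le j$ exists. This monomial cannot cancel, because different sets of powers of $q$ have different sums. So $\ell(\psi_t^jY)\ne0$ for some $t$, a contradiction.

\smallskip
\emph{Case 5: $e>0$ and $f>0$.} Now $\psi_t=\psi$ on $\mathsf M_e$. Let $\bar C$ be the identity component of the algebraic group $\{(s,X):X=\psi(X-sY)\}$, and let $\bar C_0\subseteq\mathsf M_e$ be its fiber over $s=0$.

The span of $\bar C_0$ is $\psi$-stable, and it contains $Y$. Otherwise there is a linear form $\kappa$ with $\kappa\circ\psi=\kappa^q$ that kills $\bar C_0$ but not $Y$. Then $\kappa(X-sY)$ descends along the \'etale isogeny $\bar C\to\mathbb G_a$ to a polynomial $P(s)$ with $P^q-P=\kappa(Y)s$. This is impossible for reasons of degree.

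Fix $X\in\bar C_0$, and let $(t,g')\in C(\phi,h')$. There is a point $(0,g)\in C(\phi_t,h)$ with $\bar g=X$. So $\gamma=g'gg'^{-1}$ lies in $J\cap\Pcal_e$ and satisfies $\bar\gamma=X$ and $g'^{-1}\gamma g'\in K$. For fixed $\gamma$, the last condition is closed on $C(\phi,h')$. It depends only on the image of $\gamma$ in a finite quotient of $J\cap\Pcal_e$. Since $C(\phi,h')$ is irreducible, one $\gamma$ with $\bar\gamma=X$ satisfies it at all points, including $(0,1)$.

Therefore $\gamma^{-1}g'^{-1}\gamma g'\in K\cap\Pcal_{m-1}$, and $\ell([X,\bar g'])=0$ on $C(\phi,h')$. Write $\bar h'(t)=tY'$. As $X$ was arbitrary, we get $\ell([\psi^jY,\psi^nY'])=0$ for all $j,n\ge1$. This contradicts \eqref{Triangle} and completes the proof.
\end{proof}

\appendix

\section{A lemma on root systems}

Let $\eta\in V$ be dominant and $\sigma$-invariant, and put $f(\xi)=\max_O\pair{\omega_O}{\xi^+-\eta}$. Let $w\in W\sigma$, let $V'\subseteq V$ be a $w$-stable intersection of root hyperplanes, and let $\mu\in V'$. Put $\lambda_O=\pair{\omega_O}{\mu^+-\eta}$.

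\begin{lemma}\label{RootLemma}
Assume that $f(\mu)>0$. Assume also that $\lambda_O\le0$ whenever some $w$-fixed vector of $V'\cap W\omega_O$ lies in a closed Weyl chamber with $\mu$. Then for all $\beta\in R\cup\{0\}$ and $C>1$ there is $\xi\in V'$ such that, for all small $\eps>0$,
\[
C\bigl(f(\mu+\eps(w\xi-\xi))-f(\mu)\bigr)<\eps\min\{0,\pair\beta\xi\}.
\]
\end{lemma}

\begin{proof}
The function $f$ is convex and piecewise affine. Its subdifferential $\Sigma$ at $\mu$ is the convex hull of the vectors $u\omega_O$, where $u\in W$, $u\mu^+=\mu$, and $\lambda_O=f(\mu)$. Suppose that no $\xi$ exists. Then the compact convex set
\[
\{w^{-1}\chi-\chi-\theta\beta:\chi\in\Sigma,\ 0\le\theta\le1/C\}
\]
has a non-negative support function on $V'$. So there are $\chi\in\Sigma$ and $0\le\theta<1$ with
\begin{equation}\label{Lagrange}
w^{-1}\chi-\chi-\theta\beta\perp V'.
\end{equation}
The orthogonal projection to $V'$ is the average over the pointwise stabilizer of $V'$ in $W$. It preserves $\Sigma$ and commutes with $w$. So we may assume that $\chi\in V'$.

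Write $\chi$ as a convex combination of the vectors $u\omega_O$, and let $\omega'$ be the same combination of the $\omega_O$. Then
\[
\chi^+\le\omega',\qquad\pair\chi\mu=\pair{\omega'}{\mu^+},\qquad\pair{\omega'}{\mu^+-\eta}=f(\mu).
\]
It follows that $\pair\chi\mu=\pair{\chi^+}{\mu^+}$. After conjugating everything by $W$, we may therefore assume that $\chi$ and $\mu$ are both dominant.

Let $\omega=\sum c_O\omega_O$ be minimal among the dominant $\sigma$-invariant vectors with $\chi\le\omega\le\omega'$. Then $\pair\omega\mu=\pair{\omega'}\mu$ and $\pair\omega\eta\le\pair{\omega'}\eta$, so $f(\mu)\le\sum c_O\lambda_O$. Let $S$ be the set of orbits with $c_O>0$ and $\lambda_O>0$. Since $\lambda_O\le f(\mu)$, we obtain
\begin{equation}\label{Mass}
\sum_{O\in S}c_O\ge1 .
\end{equation}

Fix $O\in S$. Call $\alpha\in O$ \emph{tight} if $\pair{\omega_\alpha}{\omega-\chi}=0$. Tight roots exist, for otherwise we could subtract a small multiple of $\sum_{\alpha\in O}\alpha$ from $\omega$. If $\alpha$ is tight, then $\omega-\chi$ is a non-negative combination of the other simple roots. So $\pair\chi{\alpha^\vee}\ge c_O>0$. In particular, the stabilizer of $\chi$ fixes $\omega_\alpha$, so $\omega_\alpha\in V'$.

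We claim that $\theta\pair{\omega_\alpha}\beta<0$ for some tight $\alpha\in O$. Otherwise \eqref{Lagrange} gives, for every tight $\alpha$,
\[
\pair{\omega_\alpha}\omega=\pair{\omega_\alpha}\chi\le\pair{w\omega_\alpha}\chi\le\pair{\omega_{\sigma\alpha}}\chi\le\pair{\omega_{\sigma\alpha}}\omega=\pair{\omega_\alpha}\omega .
\]
So equality holds throughout, and $\sigma\alpha$ is tight. Then $\pair\chi{\sigma\alpha^\vee}>0$, and equality in the second inequality forces $w\omega_\alpha=\omega_{\sigma\alpha}$. Going around the orbit, we find that $\omega_O$ lies in $V'$ and is fixed by $w$. Hence $\lambda_O\le0$, contrary to $O\in S$. This proves the claim.

Thus $\theta>0$, and $-\beta$ is a positive root whose support contains a tight root from each $O\in S$. By \eqref{Mass} we get $\pair\chi{-\beta^\vee}\ge1$. On the other hand, \eqref{Lagrange} says that $w^{-1}\chi$ is the projection of $\chi+\theta\beta$ to $V'$. So $|\chi|\le|\chi+\theta\beta|$, which means $\pair\chi{-\beta^\vee}\le\theta<1$. This is a contradiction.
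\end{proof}

\end{document}
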